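# The number of real bitangents of a plane curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every degree $d$ we construct a smooth real plane curve all of whose $\frac12d(d-2)(d^2-9)$ bitangents are real. We find the minimal number of real bitangents in odd degree, and we show that for $d\ge5$ every even number between the minimum and the maximum occurs. This completely solves a problem of Blomme, Brugallé and Garay.

## 1. Introduction

A plane curve of degree $d$ is *generic* if it is smooth and its dual has only nodes and ordinary cusps. Equivalently, it is smooth and meets every line in at least $d-2$ distinct complex points. By Plücker, such a curve has $3d(d-2)$ flexes and
$$M_d=\tfrac12\,d(d-2)(d^2-9)$$
bitangents. For a generic real curve $C$, let $b(C)$ be the number of real bitangents. It is even, because $M_d$ is even.

Plücker found a quartic with 28 real bitangents in 1839, and Zeuthen showed that the values of $b$ for quartics are $4,8,16,28$. Blomme, Brugallé and Garay [BBG, Problem 1.1] ask which values occur in degree $d$, what the largest one is, and for which $d$ it equals $M_d$. To my knowledge, these questions were open for every $d\ge5$. The best previous results are the following.

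* Kaihnsa, Kummer, Plaumann, Sayyary Namin and Sturmfels [K+] found sextics with 306 real bitangents. This was raised to 318, out of 324, in [BBG].
* For even $d$ there are curves with $b\ge M_d-\frac16d(d-2)(d-4)$ [BBG, Theorem 1.11].
* For even $d$ one has the sharp bound $b\ge\frac12d(d-2)$ [BBG, Corollary 1.3]. For any $d$, Blomme [Bl] obtains $b\ge\frac12(d-a)(d-a-2)$ when some general line meets $\mathbb RC$ in $a$ points.

Put
$$\mu_d=\begin{cases}\frac12d(d-2)&d\text{ even},\\ \frac12(d+1)(d-3)&d\text{ odd}.\end{cases}$$

**Theorem 1.** *For every $d\ge4$ there is a generic real curve of degree $d$ whose $M_d$ bitangents are all real, with real points of contact. The same holds with $\mathbb R$ replaced by any $p$-adic field.*

**Theorem 2.** *Every generic real curve $C$ of degree $d$ satisfies $b(C)\ge\mu_d$.*

**Theorem 3.** *For $d\ge5$, the values of $b$ on generic real curves of degree $d$ are exactly the even integers in $[\mu_d,M_d]$.*

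For example, quintics realize $6,8,\dots,120$ and sextics realize $12,14,\dots,324$. Theorem 2 is new for odd $d$.

Theorem 1 is proved in §3. We use Viro's patchworking [Vi] and read the bitangents off a tropical dual curve; compare [BL], [IL], [LM]. The new idea is to triangulate the Newton triangle along a sublattice of index three. The local pieces are then cubics and conics, and the quadratic equations that govern the bitangents all have square discriminant.

Theorem 2 is proved in §4 from an inequality for embedded curves in $\mathbb{RP}^2$. Theorem 3 is proved in §5. It also uses the description of Harnack curves by Kenyon and Okounkov [KO], the rigid isotopy classifications in degrees 5 and 6, and one sextic from [BBG].

## 2. Preliminaries

Let $\operatorname{fl}(C)$ be the number of real flexes of a generic real curve, and $b_0(C)$ the number of real bitangents with non-real contact points. Klein's formula (see [Ro]) states that
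$$\operatorname{fl}(C)+2b_0(C)=d(d-2).\tag{1}$$

A *bitangency* of any curve is an unordered pair of distinct smooth non-flex points with the same tangent line. The two corresponding branches of the dual curve cross transversally. Hence a bitangency extends uniquely to all nearby curves.

Suppose a real curve $C$ of degree $d$ has $M_d$ bitangencies, exactly $b$ of which are invariant under conjugation. Then every nearby generic real curve has exactly $b$ real bitangents. In this situation we also write $b(C)=b$.

A *rigid isotopy class* is a connected component of the space of smooth real curves of degree $d$. The three degenerations in the next proof were noted for sextics in [K+].

**Lemma 2.1.** *Let $d\ge5$. The values of $b$ on a rigid isotopy class form an interval of even integers.*

*Proof.* Call $d-\#(L\cap C)$ the *excess* of a complex line $L$. For $e\le4$, binary forms of excess at least $e$ form a cone of codimension $e$. So the curves having a line of excess at least 4 have codimension at least 2.

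The restrictions of an equation to two fixed lines are arbitrary, subject to agreeing at the common point. This linear condition does not vanish identically on any component of the product of the two cones. So the curves having two lines of excess at least 3 have codimension at least $6-4=2$. Removing the closures of both loci leaves the rigid isotopy class connected.

A remaining curve has at most one line of excess 3. Its contact type is $(4)$, $(3,2)$ or $(2,2,2)$, and in each case it gives a point of the dual curve with $\delta=3$. The total $\delta$-invariant of the dual curve is $M_d+3d(d-2)$, and there are at most $3d(d-2)$ cusps. So there are at least $M_d-3$ bitangencies. The values of $b$ near any remaining curve therefore differ by at most 3, hence by at most 2. The lemma follows by connectedness. ∎

**Lemma 2.2.** *If $b$ occurs in degree $d-2$, then $b+2(d-2)$ occurs in degree $d$.*

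*Proof.* Multiply the equation of a generic curve by $x^2+y^2+z^2$ and perturb it to a generic one. The real part undergoes a $C^\infty$-small deformation. This changes neither the number of real flexes nor the number of bitangents with real contact points. By (1), $b_0$ increases by $2(d-2)$. ∎

## 3. Curves with only real bitangents

Let $d\ge4$ and $g=\frac12(d-1)(d-2)$. Throughout, $(i,j,k)$ denotes a permutation of $(1,2,3)$.

### 3.1. The triangulation

Let $\Pi=\{X\in\mathbb R^3:X_1+X_2+X_3=d\}$ and $T=\Pi\cap\mathbb R^3_{\ge0}$. With $e_1,e_2,e_3$ the standard basis, put
$$u_k=2e_k-e_i-e_j,\qquad o=(0,0,d),\qquad\Lambda=o+\mathbb Zu_1+\mathbb Zu_2 .$$
Let $l_{ij}\in\{0,1,2\}$ be the residue of $o_i-o_j$ modulo 3. For any fixed $i,j$, a lattice point $m\in\Pi$ lies in $\Lambda$ if and only if $m_i-m_j\equiv l_{ij}\pmod 3$.

Let $V$ consist of $\Lambda\cap T$ and the corners of $T$. We use three kinds of triangles with vertices in $V$, called *cells*.

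* **Inner cells.** The centre is an interior lattice point $z$ of $T$ with $z\notin\Lambda$. The vertices are the three points $z+e_i-e_j$ that lie in $\Lambda$.
* **Border cells.** The centre is a point $z\in\Lambda$ with $z_j=-1$ and $z_i,z_k\ge2$. The vertices are $z-u_i$, $z-u_k$ and $z+u_j$. The first two span the *base*, which lies on $m_j=0$.
* **Corner cells.** If $de_k\notin\Lambda$, take the vertices $de_k$, $(d-1)e_k+e_i$ and $(d-2)e_k+2e_j$, with $i,j$ ordered so that the last two lie in $\Lambda$. The centre is $(d-1)e_k+e_j$.

The normalized areas of these cells are $3,3,2$. The number $\kappa$ of corner cells is 0 if $3\mid d$, and 2 otherwise. There are $d-\kappa$ border cells and $I=\frac13(d^2-3d+\kappa)$ inner cells, so the total area is $d^2$.

The centre of each cell is its circumcentre, and the closed circumdisc contains no other point of $V$. Hence the cells form the Delaunay triangulation of $V$.

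Every side of a cell that is not in $\partial T$ has the form $[m,m+u_k]$. We call it a *wall of type $k$*.

Extend any height function $\nu:V\to\mathbb R$ affinely over each cell. The *vertex* $X_\Delta\in\Pi$ dual to a cell $\Delta$ is the point for which $\nu(m)-\langle m,X_\Delta\rangle$ is constant on $\Delta$. The function $\frac12|m|^2$ is strictly convex across every wall, and for it $X_\Delta$ is the centre of $\Delta$.

Let $\nu_0$ be obtained from $\frac12|m|^2$ by lowering the value at $o$ by 4. (This adjustment is needed only in §5.) Only two vertices move, those of the two border cells containing $o$. One slides from $(2,-1,d-1)$ to $(2,\frac13,d-\frac73)$, towards the adjacent vertex $(2,1,d-3)$ but without reaching it. The other moves symmetrically. So $\nu_0$ is still strictly convex across every wall.

Fix a rational $\nu$ very close to $\nu_0$ such that each function $X_i-X_j$ takes distinct values at distinct vertices $X_\Delta$. This is possible because the value at $X_\Delta$ is a linear form in the heights. Its support consists of all three corners of $\Delta$, or of the two ends of a side of $\Delta$ in $\partial T$. In either case the support determines $\Delta$, so these linear forms are distinct.

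### 3.2. The polynomials

For small $t>0$, let $C_t$ be the curve defined by
$$F_t=\sum_{m\in T\cap\mathbb Z^3}\epsilon(m)\,\alpha(m)\,t^{\nu(m)}x^m .$$
The positive numbers $\alpha(m)$ are:

* $1$ on $V$;
* $c_\Delta$ at the centre of an inner cell $\Delta$;
* $a$ at the two middle points of the base of a border cell;
* $3$ at the centre of a corner cell.

The parameters $a$ and $c_\Delta$ lie in $[1,5]$. We use two patterns of signs:

* **(P)** $\epsilon=-1$ at the centres of inner cells, and $\epsilon=+1$ elsewhere;
* **(H)** $\epsilon(m)=(-1)^{m_1m_2}$.

The *sign of a wall* is the product of $\epsilon$ over its two ends. For (P), all walls are positive. For (H), collinear walls have the same sign, since $\epsilon(m+2u_k)=\epsilon(m)$.

For $X\in\Pi$, let $F_t^X$ be $F_t(t^{-X_1}x_1,t^{-X_2}x_2,t^{-X_3}x_3)$ divided by the lowest power of $t$ that occurs. This is the equation of $C_t$ in *$X$-coordinates*. As $t\to0$, the polynomial $F_t^{X_\Delta}$ tends to
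$$f_\Delta=\sum_{m\in\Delta}\epsilon(m)\alpha(m)x^m .$$

A *$k$-critical point* of $\Delta$ is a solution of $f_\Delta=\partial_kf_\Delta=0$ in the torus $x_1x_2x_3\ne0$. For both sign patterns, $f_\Delta$ is one of the following models, up to a signed monomial factor and a signed permutation of the variables.

| cell | model | critical points |
|---|---|---|
| inner | $x^2z+y^2x+z^2y-c\,xyz$ | for $y$: $[s^2:s:1]$ with $2s^3-cs^2+1=0$; cyclically for $x$ and $z$ |
| border | $xyz+x^3+ax^2z+axz^2+z^3$ | for $x$: $x/z=-s$ with $2s^3-as^2+1=0$; symmetrically for $z$; none for $y$ |
| corner | $xz+y^2+3yz+z^2$ | for $y$: $[5:-6:4]$; for $z$: $[-5:1:1]$ and $[1:-1:1]$; none for $x$ |

In the first row for (H), we use that the four lattice points of an inner cell represent all four classes modulo 2, so their signs have product $-1$.

The cubic $2s^3-cs^2+1$ has discriminant $4(c^3-27)$. It has three real roots for $c>3$ and one for $c<3$. For the rest of §3, assume that all parameters differ from 3. Then the listed points lie in the torus and are transversal solutions of their equations.

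For the inner model $f$ we have $f-yf_y=x(xz-y^2)$. Restoring the signs, every $k$-critical point $p$ of an inner cell satisfies
$$p_ip_j=\sigma_0\,p_k^2,\tag{2}$$
where $\sigma_0$ is the sign of the wall of type $k$ of that cell.

### 3.3. The tropical dual curve

Define a weighted graph $D\subset\Pi$ with the following pieces.

* For each wall of type $k$, an *edge of type $k$* and weight 1 joins the vertices of the two adjacent cells.
* For each cell $\Delta$ with $k$-critical points, there is a *ray of type $k$*, namely $X_\Delta+\mathbb R_{\ge0}u_k$. Its weight is the number of these points.

Identify directions in $\Pi$ with $\mathbb R^3/(1,1,1)$, equipped with the lattice $\mathbb Z^3/(1,1,1)$. A ray of type $k$ has primitive direction $e_k$, and an edge of type $k$ has primitive direction $\pm(e_i-e_j)$. By the choice of $\nu$, no ray contains a vertex other than its origin.

A *crossing* is a pair of pieces that meet at an interior point of both. Two edges never cross, since they belong to the tropical curve defined by $\nu$. The *multiplicity* of a crossing is the product of the two weights and the absolute determinant of the primitive directions. This determinant is 2 for a ray and an edge of the same type, and 1 otherwise. Let $\operatorname{cr}(D)$ be the sum of all multiplicities.

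For a set $S$ of inner cells, let $D_S$ be obtained from $D$ by lowering the weights of their rays from 3 to 1. Put
$$U(n)=2n(n-1)+4n(d-3)+2(d-2)(d-3).$$

**Lemma 3.1.** *We have $\operatorname{cr}(D_S)=U(g-|S|)$. In particular, $\operatorname{cr}(D)=U(g)=M_d$.*

*Proof.* The table lists the weighted directions leaving each vertex. In each case they sum to zero, so they are the sides of a convex lattice polygon. The last column gives its normalized area.

| vertex | weighted directions | area |
|---|---|---|
| inner, with ray weight $w$ | $we_1,\ we_2,\ we_3,\ e_i-e_j,\ e_j-e_k,\ e_k-e_i$ | $w^2+6w+3$ |
| border | $3e_i,\ 3e_k,\ e_j-e_i,\ e_j-e_k$ | $12$ |
| corner | $e_j,\ 2e_k,\ e_i-e_k$ | $2$ |

Thus $D_S$ is a balanced tropical curve. In $D$, the weight of the ray of type $k$ of a cell equals the area of the cell minus the lattice length of its side on $m_k=0$, if it has one. So the rays of each type have total weight $N=d^2-d$ in $D$, and $N-2s$ in $D_S$, where $s=|S|$.

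Therefore $D_S$ is dual to a subdivision of a standard triangle of side $N-2s$. Each crossing point contributes a zonotope, whose normalized area is twice the sum of the multiplicities at that point. Adding areas gives
$$(N-2s)^2=30I-20s+12(d-\kappa)+2\kappa+2\operatorname{cr}(D_S)=10d^2-18d-20s+2\operatorname{cr}(D_S).$$
Hence $\operatorname{cr}(D_S)=M_d-2s(N-s-5)=U(g-s)$. ∎

**Proposition 3.2.** *For small $t$, the curve $C_t$ has $M_d$ bitangencies. They arise from the crossings of $D$ as follows.*

1. *Two crossing rays give one bitangency for each choice of a critical point for each ray. It is real if and only if both critical points are real.*
2. *A ray crossing an edge of another type gives one bitangency for each critical point of the ray. It is real if and only if that point is real.*
3. *A ray crossing an edge of the same type $k$, whose wall has sign $\sigma$, gives two bitangencies for each critical point $p$ of the ray. They are real if and only if $p$ is real and $\sigma p_i/p_j>0$.*

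*Here "real" means that both contact points are real. The other bitangencies are not invariant under conjugation.*

*Proof.* Let $Y$ be a crossing point. Write lines as $\sum\eta_ix_i=0$ in $Y$-coordinates. We describe branches of the dual curve of $C_t$ in the $\eta$-torus.

Suppose $Y$ lies on an edge of type $k$ whose wall has sign $\sigma$. Then $F^Y_t$ tends to a monomial multiple of $x_ix_j+\sigma x_k^2$. So a branch of the dual curve converges to the dual conic
$$\eta_k^2+4\sigma\eta_i\eta_j=0.\tag{3}$$

Now suppose $Y$ lies on a ray, so that $Y\equiv X+\lambda e_k$ with $X=X_\Delta$ and $\lambda>0$. Let $p$ be a $k$-critical point of $\Delta$. The tangent line at the point with $X$-coordinates $x$ has
$$(\eta_i,\eta_j,\eta_k)=\big(\partial_iF_t^X,\ \partial_jF_t^X,\ t^{-\lambda}\partial_kF_t^X\big)(x).$$
Work in an affine chart, and let $s$ range over a compact subset of $\mathbb C^*$. By the implicit function theorem, the system
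$$F^X_t=0,\qquad \partial_kF_t^X=t^\lambda s$$
has a unique solution near $p$. It is holomorphic in $s$ and tends to $p$. Its tangent line tends to $(\partial_if_\Delta(p),\partial_jf_\Delta(p),s)$. By Euler's identity, this parametrizes the line
$$p_i\eta_i+p_j\eta_j=0.\tag{4}$$

In both cases the parametrized branch converges to an immersion, so its points are not flexes.

Two lines (4) of different types meet transversally at one point of the torus. So do a line (4) and a conic (3) of different types. For equal types, put $(\eta_i,\eta_j)=(p_j,-p_i)$. Then (3) becomes
$$\eta_k^2=4\sigma p_ip_j,\tag{5}$$
which gives two transversal intersections. All these intersections persist for small $t$.

Each contact point so obtained converges to a point of the torus in $X$-coordinates for exactly one $X\in\Pi$. We call this $X$ its position. The two contact points of an intersection have different positions, so they form a bitangency.

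The two positions and the two limits determine the crossing and all the choices made. So the bitangencies are distinct, and there are $\operatorname{cr}(D)=M_d$ of them. Conjugation preserves positions and conjugates limits. By uniqueness in the implicit function theorem, this gives the assertions on reality. ∎

### 3.4. Crossings of a ray and an edge of the same type

Consider an inner cell with centre $z$. Call its ray of type $k$ *exceptional* if, for one of the two orders of $i,j$,
$$z_i-z_j\in\{l_{ij}+2,\ l_{ij}+5,\ l_{ij}+8,\dots\}\quad\text{and}\quad(k,\,z_i-z_j)\ne(3,2).$$

**Lemma 3.3.** *A ray of type $k$ that crosses an edge of type $k$ belongs to an inner cell $\Delta$. The wall of that edge is collinear with the wall of type $k$ of $\Delta$, except that an exceptional ray may cross one further edge of type $k$.*

*Proof.* Disjointness of a closed ray and a closed edge is an open condition. A ray and an edge issuing from the same vertex do not cross. So we may compute with $\nu_0$.

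The function $h=X_i-X_j$ is constant along rays of type $k$. The walls of type $k$ lie on lines $h=l$ with $l\equiv l_{ij}\pmod 3$. At the vertex of a cell adjacent to such a wall, $h$ takes the following values, up to exchanging $i$ and $j$.

* For an inner or corner cell, $h=l\pm1$.
* For an unmoved border cell with base on $m_j=0$, $h=l+3$. Here $l\ge0$, and there is at most one such cell for each $l$.
* For a moved border cell, either $k=3$, $l=0$ and $h=\frac53$, or $l=d-3$ and $h=l+\frac13$.

A ray of an inner cell has $h=l\pm1$, where $h=l$ is the line of its own wall. It can therefore meet an edge belonging to another line $l'$ only if $h=l'+2$ and that edge ends at an unmoved border vertex with $h=l'+3$. Then the ray is exceptional, and the edge is unique.

All edges lie in the convex set $-1\le X_1,X_2,X_3\le d-1$. The rays of unmoved border cells leave this set at once, and so do the corner rays of weight 2.

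A moved ray of type 3 has $|h|=\frac53$. The only edge of type 3 on which $h$ takes this value is the ray's own edge.

The other moved rays have $h=l+\frac13$ with $l=d-3$. The corner rays of weight 1 have $h=l+1$ with $l=d-2$. In both cases, the ray's own wall is the only wall of type $k$ on the lines $h\ge l$. Edges belonging to smaller lines satisfy $h\le l$. So these rays cross no edge of their type. ∎

### 3.5. Proof of Theorem 1

Take the pattern (P) with $a=c_\Delta=4$. All critical points are real, so the bitangencies of kinds 1 and 2 are real. By Lemma 3.3, those of kind 3 come from rays of inner cells. All walls are positive, so (2) turns equation (5) into
$$\eta_k^2=4p_k^2 .$$
Hence these are real too. Thus $C_t$ has $M_d$ bitangencies with real contact points, and so does every nearby generic real curve.

Over a $p$-adic field $K$, take $a=c_\Delta=\varpi^2$ with $\varpi\in K$ of large absolute value. By Hensel's lemma, $2s^3-\varpi^2s^2+1$ has roots in $K$ close to $\pm1/\varpi$. So it has three distinct roots in $K$, and all critical points are $K$-rational.

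Write $t=\tau^r$, where $r$ clears the denominators of all exponents. Each bitangency in Proposition 3.2 is then given by a system that is polynomial in $\tau$ and has a nondegenerate $K$-rational solution at $\tau=0$. The implicit function theorem over $K$ gives $M_d$ distinct bitangencies with $K$-rational contact points for small $\tau\in K^*$. They persist on nearby generic curves over $K$. ∎

**Remark.** Let $d=4$, and lower $c_\Delta$ to 2 in none, one or both of the inner cells. Lemma 3.1 gives $28$, $16$ and $8$ real bitangents, in agreement with Zeuthen's list.

## 4. The lower bound

For affine ovals, the next inequality follows from Fabricius-Bjerre's formula [FB]. Thorbergsson and Umehara [TU] prove a related identity for the special class of anti-convex pseudolines.

**Proposition 4.1.** *Let $\Omega$ be a component of the real part of a generic curve. Suppose $\Omega$ has $\varphi$ flexes, and $\beta$ lines are tangent to $\Omega$ at two points. Then $2\beta\ge\varphi$ if $\Omega$ is an oval, and $2\beta\ge\varphi-3$ if $\Omega$ is a pseudoline.*

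*Proof.* Parametrize $\Omega$ regularly by an analytic map $\gamma:\mathbb R\to\mathbb R^3\setminus\{0\}$. We arrange that $\gamma(p+1)=\gamma(p)$ for an oval and $\gamma(p+1)=-\gamma(p)$ for a pseudoline. Let $T_p$ be the tangent line at $\gamma(p)$. In the strip $p\le q\le p+1$, let $R$ be the zero set of the analytic function
$$\frac{\det(\gamma(p),\gamma'(p),\gamma(q))}{\sin^2\pi(q-p)} .$$

In the open strip, $R$ is the set where $\gamma(q)\in T_p$. The $q$-derivative vanishes at such a point only when $T_p=T_q$. In that case $\gamma(p)$ is not a flex, so the $p$-derivative is nonzero. Thus $R$ is smooth there. Modulo translation by $(1,1)$, the function $p$ has exactly $2\beta$ critical points on $R$.

The set $R$ meets each boundary line of the strip exactly at the flexes. Near a flex $(p_0,p_0)$, it is given to first order by $q-p_0=-2(p-p_0)$. So $p$ decreases as $R$ enters the strip from the lower boundary. Likewise, $p$ increases as $R$ enters from the upper boundary.

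Modulo translation, $R$ therefore consists of $\varphi$ arcs and some circles. An arc with both ends on the same boundary line contains a critical point of $p$. Call an arc *free* if it contains no critical point, and let $c$ be the number of free arcs modulo translation. Then
$$2\beta\ge\varphi-c .$$
A free arc $A$ is a graph $q=\phi_A(p)$ over an interval $[r_A,s_A]$, with $\phi_A(r_A)=r_A+1$ and $\phi_A(s_A)=s_A$.

*Ovals.* In the interior of a free arc, write $\gamma(q)=\xi\gamma(p)+\zeta\gamma'(p)$. Since $\Omega$ is embedded, $\zeta\neq0$. But $\zeta>0$ near the lower end, and $\zeta<0$ near the upper end because $\gamma(q)=\gamma(q-1)$. So $c=0$.

*Pseudolines.* We show that $c\le3$. Let $\iota(p,q)=(q,p+1)$, a glide reflection of the strip. In the open strip, $\iota R$ is the set where $\gamma(p)\in T_q$. So the interior of a free arc does not meet $\iota R$.

The free arcs and their images under $\iota$ join the two boundary lines and have disjoint interiors. Number them by $\mathbb Z$ in their order along the strip. The map $\iota$ shifts the numbers by $c$, and the free arcs occupy every residue modulo $c$.

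*Claim. If $A$ and $B$ are free and $A<B<\iota A$, then $B$ and $\iota A$ are consecutive.*

Comparing endpoints gives $r_A<r_B\le s_A<s_B$. If $r_B=s_A$, then $B$ and $\iota A$ share their upper endpoint. No third arc ends there, so they are consecutive.

If $r_B<s_A$, then $\phi_A<\phi_B$ on $[r_B,s_A]$. Consider the path
$$p\longmapsto(\phi_A(p),\phi_B(p)),\qquad r_B\le p\le s_A .$$
It runs in the open strip from a point of $\iota A$ to a point of $B$. For intermediate $p$, the points $\gamma(\phi_A(p))$ and $\gamma(\phi_B(p))$ are distinct, and the line joining them is $T_p$. This line is transversal to $\Omega$ at both points, because $A$ and $B$ are free. So the interior of the path avoids $R\cup\iota R$, and no arc separates $B$ from $\iota A$. This proves the claim.

Take two free arcs that are not translates of each other. After translating one of them and possibly exchanging the two, they satisfy $A<B<\iota A$. By the claim, their numbers differ by $\pm1$ modulo $c$. So any two distinct residues modulo $c$ are adjacent, which forces $c\le3$. ∎

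**Proof of Theorem 2.** The real part contains one pseudoline if $d$ is odd, and none if $d$ is even. Summing Proposition 4.1 over the components gives $2(b-b_0)\ge\operatorname{fl}(C)-3$ for odd $d$, and $2(b-b_0)\ge\operatorname{fl}(C)$ for even $d$. Now apply (1). ∎

## 5. All intermediate values

Let $d\ge5$. We exhibit rigid isotopy classes whose intervals of values overlap.

### 5.1. Smoothness of the curves $C_t$

**Lemma 5.1.** *Let $t\to0$ along a sequence, with the parameters converging in $[1,5]$. Suppose that $C_t$ is singular at a point $P_t$. Then, along a subsequence, there is an inner cell $\Delta$ such that $c_\Delta\to3$ and $P_t$ converges in $X_\Delta$-coordinates to the point $[1:1:1]$ of the model.*

*Proof.* Pass to a subsequence along which $[t^{\nu(m)}P_t^m]_m$ converges in projective space. By the standard toric degeneration attached to $\nu$ (see [GKZ]), the limit is supported on the lattice points of one face of the triangulation. On that face it is proportional to $(\zeta^m)$ for some point $\zeta$ of the torus.

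The equations $x_i\partial_iF_t=0$ pass to the limit. So the truncation of the polynomial to this face is singular at $\zeta$. Inspecting the models and their sides leaves two possibilities: an inner cell with $c_\Delta=3$, as claimed, or the base of a border cell $\Delta$ with $a=3$.

In the second case, $P_t$ converges in the coordinates of the border model to a point with $y=0$ and $xz\ne0$. There the $y$-derivative of $f_\Delta$ is a nonzero monomial, which is a contradiction. ∎

Let $E$ denote the number of exceptional rays.

### 5.2. The largest values

**Proposition 5.2.** *For $d\ge7$, all even numbers in $[M_d-6E,M_d]$ occur. For $d=6$, all even numbers in $[300,324]$ occur.*

*Proof.* Take the pattern (P) with all $c_\Delta=4$, and let $a$ run from 4 to 2. By Lemma 5.1, this is a path of smooth curves for small $t$. At $a=4$ we have $b=M_d$.

At $a=2$, each border ray has one real critical point instead of three. So each crossing of a border ray with an inner ray loses 6 real bitangents, and each crossing of two border rays loses 8. By Lemma 2.1, it suffices to find enough of these crossings.

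A ray of type $i$ from $X$ crosses a ray of type $k$ from $X'$ exactly when
$$(X'-X)_i>(X'-X)_j>(X'-X)_k.\tag{6}$$
This condition is open, so we may test it with $\nu_0$.

For $d=6$, each side of $T$ carries two border cells, and (6) gives a crossing between their rays. The loss is at least 24.

Now let $d\ge7$, and fix an ordered pair $(i,j)$. For $r\ge0$, the number of interior lattice points of $T$ with $m_i-m_j=r$ is
$$q_r=\max\big(0,\lfloor(d-1-r)/2\rfloor\big).$$
Let $E_{ij}$ be the number of rays that are exceptional for this ordered pair, and put $l=l_{ij}$.

Let $X$ be the vertex of the border cell on $m_j=0$ that is nearest to the corner $de_k$. Then $X_j<1$. By (6), its ray of type $i$ crosses a ray of every inner cell whose centre satisfies $z_i-z_j>X_i-X_j$.

* If $k\ne3$, then $X_i-X_j=l+3$ and $E_{ij}=q_{l+2}+q_{l+5}+q_{l+8}+\cdots$. The number of crossings is at least $q_{l+4}+q_{l+5}+q_{l+8}+\cdots\ge E_{ij}-1$.
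* If $k=3$, then $X_i-X_j=\frac53$ and $E_{ij}=q_5+q_8+\cdots$. The number of crossings is at least $q_2+E_{ij}\ge E_{ij}+2$.

There are four ordered pairs of the first kind and two of the second, and they use different border rays. So there are at least $E$ crossings of a border ray with an inner ray. ∎

### 5.3. Curves with small ovals

Let $Z$ be the rational curve
$$[\theta_1^d:\theta_2^d:\theta_3^d],\qquad\theta_1+\theta_2+\theta_3=0 .$$
The parametrization is birational, because it is unramified at $\theta_1=0$ and no other point has the same image.

For an interior lattice point $m$ of $T$, take a Euclidean triangle with angles $\pi m_i/d$ and opposite side lengths $s_i$. Regard its oriented sides as complex numbers $\theta_i$. This point and its conjugate both map to
$$P_m=[(-1)^{m_1}s_1^d:(-1)^{m_2}s_2^d:(-1)^{m_3}s_3^d].$$
These $g$ points are distinct. By the genus formula they are solitary nodes, and $Z$ has no other singularity.

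By Brusotti's theorem (see [DK]), the nodes of a plane curve can be smoothed independently. So the smooth real curves near $Z$ form $2^g$ connected *chambers*. In each chamber, a prescribed set of nodes become ovals and the other nodes disappear.

**Lemma 5.3.** *There are numbers $\rho_m\in\{0,2\}$ with the following property. The chamber in which $n$ given nodes $P_m$ become ovals contains a generic curve with*
$$b=\mu_d+2n(n-1)+2\sum\rho_m\ \le\ L(n):=\mu_d+2n(n+1),$$
*where the sum is over those nodes. For $d=5$, three of the $\rho_m$ equal 0 and three equal 2.*

*Proof.* Let $\Omega$ be the one-dimensional part of $\mathbb RZ$. Its tangent lines are $\sum x_i/\theta_i^{d-1}=0$, together with the three coordinate lines. Distinct real parameters give distinct lines, so $\Omega$ has no bitangent. The Wronskian of the parametrization is a constant multiple of $(\theta_1\theta_2\theta_3)^{d-2}$.

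Let $\rho_m$ be the number of tangents to $\Omega$ through $P_m$. For even $d$, the oval $\Omega$ is convex, so $\rho_m\in\{0,2\}$. For odd $d$, we have $\rho_m=0$ if the coordinates of $P_m$ have equal signs. Otherwise, say $P_m=[-s_1^d:s_2^d:s_3^d]$. The tangents then correspond to the real solutions of
$$\frac{s_2^d}{\theta^{d-1}}+\frac{s_3^d}{(1-\theta)^{d-1}}=s_1^d .$$
On $(0,1)$, the left side is at least $(s_2+s_3)^d>s_1^d$. On each of the other two intervals there is exactly one simple solution. So $\rho_m=2$.

In every case the pencil through $P_m$ meets the dual of $\Omega$ transversally. For $d=5$, the permutations of $(3,1,1)$ give $\rho_m=0$, and those of $(1,2,2)$ give $\rho_m=2$.

Next we remove the degenerate flexes. Let $r=2$ for even $d$ and $r=3$ for odd $d$. For small $\varepsilon>0$, replace each $\theta_k^d$ by
$$\theta_k^d+\varepsilon\,\theta_k^r(\theta_i-\theta_j)^{d-r}.$$
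In the local parameter $v=\theta_k/(\theta_i-\theta_j)$, the $k$-th coordinate is $A=v^d+\varepsilon v^r$. We have $|A|,|A'|\le|vA''|$ for $|v|\le1$. So the Wronskian is $A''$ times a nonvanishing function, on a real neighbourhood of $v=0$ that is independent of $\varepsilon$.

The new real branch therefore has no flexes for even $d$, and three ordinary flexes for odd $d$. It still has no bitangent for small $\varepsilon$. Indeed, the two contact points of a bitangent would have to approach each other as $\varepsilon\to0$, and Rolle's theorem would then give two flexes between them.

Finally, perturb slightly into the given chamber, to a generic curve. The $n$ new ovals are tiny and strictly convex. By (1), $b_0=\mu_d$. Each pair of new ovals has 4 common tangents. The oval near $P_m$ has $2\rho_m$ common tangents with the main branch. ∎

### 5.4. Harnack curves with erased ovals

A smooth real curve of degree $d$ is a *simple Harnack curve* if it has $g+1$ real components, and one of them splits into three arcs such that the $k$-th arc meets the line $x_k=0$ in $d$ points and misses the other two coordinate lines. One also allows any of the other $g$ ovals to be contracted to solitary nodes [MR]. We use three known facts.

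* **(F1)** Combinatorial patchworking of a primitive convex triangulation of $T$ with signs $(-1)^{m_1m_2}$ gives a smooth simple Harnack curve [Mi, Appendix].
* **(F2)** Modulo $(\mathbb R^*)^2$, the simple Harnack curves of degree $d$ form a closed orthant. Its coordinates are the areas of the $g$ holes of the amoeba and the distances between consecutive tentacles. An area vanishes exactly when the corresponding oval is a node [KO].
* **(F3)** Three real binary forms of degree $d$, whose roots are real and lie in three disjoint arcs of $\mathbb{RP}^1$, parametrize a simple Harnack curve [KO].

For a subset $J$ of the $g$ holes, let $\mathcal H_J$ be the set of simple Harnack curves, transversal to the coordinate lines, in which exactly the ovals in $J$ are nodes. By (F2), $\mathcal H_J$ is connected up to sign changes of the coordinates. The group $PGL_3(\mathbb R)$ is connected. So, by Brusotti's theorem, the small perturbations of members of $\mathcal H_J$ that erase all the nodes lie in a single rigid isotopy class $\mathcal U_J$.

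For a set $S$ of inner cells, define $\operatorname{loss}(S)$ by counting 2 for each exceptional ray of a cell in $S$, and 6 for every other exceptional ray.

**Proposition 5.4.** *Let $n=g-|S|$. Every even number in $[L(n),\,U(n)-\operatorname{loss}(S)]$ occurs.*

*Proof.* We find two curves in one rigid isotopy class and apply Lemma 2.1.

*Step 1: a curve with many real bitangents.* Take the pattern (H) with $a=4$. Let $C$ be the curve with $c_\Delta=2$ for $\Delta\in S$ and $c_\Delta=4$ otherwise. The numbers of real critical points on the rays are the weights of $D_S$.

Collinear walls have equal signs. So by (2), a crossing of kind 3 with collinear walls gives two real bitangencies for each real critical point. Proposition 3.2 and Lemmas 3.1 and 3.3 now give
$$b(C)\ge U(n)-\operatorname{loss}(S).$$

*Step 2: $C\in\mathcal U_J$ for some $J$ with $|J|=|S|$.* First let all $c_\Delta=4$. By Viro's theorem [Vi], the position of the real curve relative to the coordinate lines is obtained by gluing the charts of the polynomials $f_\Delta$. These charts do not change when the coefficients $c_\Delta$, $a$ and $3$ are increased. For large values they are the charts of the combinatorial patchworking of the cells with signs (H). So by (F1), this curve is a smooth simple Harnack curve.

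Now vary the parameters $c_\Delta\in[1,5]$. This does not change the intersections with the coordinate lines. The inner model divided by $xyz$ is
$$x/y+y/z+z/x-c_\Delta ,$$
which has a nondegenerate minimum $3-c_\Delta$ at $[1:1:1]$. Let $\delta_\Delta$ be the nearby critical value of $F_t^{X_\Delta}$, normalized in the same way. As $t\to0$, it tends to $3-c_\Delta$ in the $C^1$ sense. So for small $t$ we may use the $\delta_\Delta\in[-\frac32,\frac32]$ as parameters.

By Lemma 5.1, the only singularities are solitary nodes, one for each $\Delta$ with $\delta_\Delta=0$. Hence all curves in the orthant $\delta<0$ are smooth simple Harnack curves. Consider the face where $\delta_\Delta=0$ on $S$ and $\delta_\Delta<0$ elsewhere. It lies in some $\mathcal H_J$ with $|J|=|S|$. The adjacent orthant, where $\delta_\Delta>0$ exactly on $S$, therefore lies in $\mathcal U_J$. It contains $C$.

*Step 3: a curve with few real bitangents.* Perturb each $\theta_k^d$ to a form with $d$ distinct real roots. By (F3), this gives a rational simple Harnack curve close to $Z$. Turning its nodes outside $J$ into ovals gives a member of $\mathcal H_J$. So one of the chambers at $Z$ with $n$ new ovals is contained in $\mathcal U_J$. By Lemma 5.3, $\mathcal U_J$ contains a generic curve with $b\le L(n)$. ∎

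### 5.5. Proof of Theorem 3

By Theorem 2 and Plücker's formula, no value outside $[\mu_d,M_d]$ occurs. We show that every even value in this interval occurs.

**Degree 5.** There are four inner cells. Their centres satisfy $|z_i-z_j|\le2$, and $l_{ij}=0$ only for $k=3$. So there are no exceptional rays. Proposition 5.4 with $n=2,\dots,6$ gives the intervals
$$[18,32],\quad[30,48],\quad[46,68],\quad[66,92],\quad[90,120].$$

By Kharlamov [Kh], the quintics with exactly one oval form a single rigid isotopy class. So do the quintics with exactly two ovals, not nested. By Lemma 5.3, the first class realizes 6 and 10, and the second realizes 10 and 18. Lemma 2.1 gives the remaining values.

**Degree 6.** By Nikulin [Ni], the sextics whose real part is a single oval form one rigid isotopy class. This class realizes 12 by Lemma 5.3, and a value of at least 300 by [BBG, Theorem 1.8]. Lemma 2.1 and Proposition 5.2 give every even number in $[12,324]$.

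**Degree $d\ge7$.** We argue by induction from degree $d-2$. Put $n_0=g-I$. Then $I\le2n_0$ and $n_0\le\frac13(g+2)$.

Each inner cell has at most two exceptional rays. Indeed, the ordered pairs $(i,j)$ with $z_i-z_j\equiv l_{ij}+2\pmod3$ form a 3-cycle, and the inequality $z_i>z_j$ cannot hold all the way around it. For $n=g-|S|$, this gives
$$\operatorname{loss}(S)\le4\big(|S|+3(I-|S|)\big)=4\big(I+2(n-n_0)\big)\le8n .$$
Moreover,
$$U(n)-8n-L(n+1)=4n(d-7)+2(d-2)(d-3)-\mu_d-4\ \ge\ 0 .$$

So Proposition 5.4 covers $[L(n),L(n+1)]$ for every $n$ with $n_0\le n<g$. For $S=\emptyset$ it covers $[L(g),M_d-6E]$. Together with Proposition 5.2, this gives all even numbers in $[L(n_0),M_d]$.

Since $\mu_d=\mu_{d-2}+2(d-2)$, induction and Lemma 2.2 give all even numbers in $[\mu_d,\,M_{d-2}+2(d-2)]$.

It remains to check that these two ranges overlap. Let $g'=\frac12(d-3)(d-4)$. For $d\ge7$ we have $n_0\le\frac13(g+2)\le g'$. Therefore
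$$M_{d-2}=2g'(g'-1)+4g'(d-5)+2(d-4)(d-5)\ \ge\ 2n_0(n_0+1)+\mu_{d-2}.$$
This says that $M_{d-2}+2(d-2)\ge L(n_0)$, which completes the proof. ∎
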